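# Entire curves and genus bounds on Horikawa surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Results

A *Horikawa surface* is a minimal complex surface of general type with $K^2=2p_g-4$ (first kind) or $K^2=2p_g-3$ (second kind). For $p_g\ge7$ it carries a genus 2 fibration $\pi:X\to\mathbb P^1$. In that range the moduli space is irreducible unless $K^2\equiv0,7\pmod 8$, when it has two components. The *principal* component is the one whose general member has Horikawa's type $(0)$ or $(1)$.

### Previous results

- Aravena, Negrete and Yeong [ANY] prove that a very general Horikawa surface with $p_g\ge5$, or of the first kind with $p_g\in\{3,4\}$, has finitely many rational and elliptic curves. They do not treat transcendental entire curves, and they leave pseudo-algebraic hyperbolicity in Demailly's sense open.
- Demailly's genus bound was known for very general double planes branched in degree 10 [RR] and very general quintics [CR]. Liu [Li] constructed Brody hyperbolic double planes branched in degree 10.
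- Brotbek, de Oliveira and Rousseau [BDR] construct special Horikawa surfaces that satisfy the Green–Griffiths–Lang conjecture. Their canonical models have at least ten $E_7$ points. They also show that generic surfaces of the first kind have no symmetric differentials.
- Guo, Hou and Xie [GHX] prove that almost every hypersurface of degree at least $2n-2$ in $\mathbb P^n$ is hyperbolic when $n$ is large, and announce an extension to cyclic covers. A fibred Horikawa surface is never hyperbolic, because of its singular fibres.

### New results

**Theorem A.** *There are absolute constants $p_0$ and $c_0>0$ with the following property. Let $\mathcal M$ be the principal component of the moduli space of Horikawa surfaces of either kind, with $p_g\ge p_0$. There are a smooth dense Zariski open set $U\subset\mathcal M$ and a Euclidean closed set $\mathcal E\subset U$, of real Hausdorff codimension at least $c_0p_g$, such that for every $X\in U\setminus\mathcal E$:*

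1. *every nonconstant holomorphic map $\mathbb C\to X$ has image in a singular fibre of $\pi$;*
2. *the Kobayashi pseudodistance separates any two distinct points that do not lie in the same singular fibre.*

So the Green–Griffiths–Lang conjecture holds on a Euclidean open dense subset of $\mathcal M$ of full measure. Even for rational and elliptic curves this goes beyond a "very general" statement. For example, it applies to a dense set of surfaces defined over $\overline{\mathbb Q}$.

**Theorem B.** *Let $X$ be a very general Horikawa surface with $p_g\ge3$, of either kind and in any component. Let $\mathcal A$ be ample on $X$. There is $\varepsilon>0$ such that all but finitely many integral curves $C\subset X$ satisfy*
$$2g(C)-2\ge\varepsilon\,\mathcal A\cdot C,$$
*where $g$ is the geometric genus.*

Theorem B implies the main theorem of [ANY] and settles the question left open there. It also covers the second kind with $p_g=3,4$.

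I have not computed $p_0$, and Theorem A does not cover the non-principal components. The only family missing from Theorem B is $p_g=2$, $K^2=1$.

### Method and credit

The scheme of Section 5 is due to Guo, Hou and Xie [GHX]: truncate discs, add a dual tuple, form the graph of the residuals, and apply the coarea formula with a plurisubharmonic weight. I prove the version needed here.

The new difficulty is that every surface in the family contains arbitrarily large discs in its singular fibres. Sections 3 and 4 produce discs that move in the base, with estimates uniform in $p_g$. They use the idea of Grauert's proof of the Mordell conjecture over function fields [Gr]. The vector field arguments follow Clemens, Ein and Voisin [Voi]. The moving line in Section 7 comes from [CR].

## 2. Preliminaries

On the Hirzebruch surface $\mathbb F_d$, let $\Gamma$ be a fibre and $\Delta$ a section with $\Delta^2=-d$. Put $\Delta_\infty=\Delta+d\Gamma$. Use homogeneous coordinates $t_0,t_1$ of class $\Gamma$, $x_0$ of class $\Delta$, and $x_1$ of class $\Delta_\infty$. Put $n=p_g-1$.

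We use Horikawa's classification [Ho]; see also [ANY, §2]. With four exceptions, the general member of a component with $p_g\ge3$ is the minimal model of a smooth double cover of a surface $\Sigma$. Here $\Sigma$ is $\mathbb F_d$ blown up at zero, one or two points of the fibre $t_0=0$. The branch curve is a general member of $|D|$, where $D=a\Delta+b\Gamma-4\sum E_i$.

| Component | $d$ | $(a,b)$ | Points blown up |
|---|---|---|---|
| first kind, principal, $n\ge3$ | $0$ or $1$, with $n-d$ odd | $(6,n+3+3d)$ | none |
| second kind, principal, $n\ge3$ | $0$ or $1$, with $n-d$ odd | $(6,n+5+3d)$ | two general points |
| first kind, $n=4k+1\ge9$ | $(n+3)/2$ | $(6,5d)$ | none |
| second kind, $n=4k\ge8$ | $(n+2)/2$ | $(6,5d+3)$ | $x_0=0$ and $x_1=0$ |
| type $(1^*)$, $n=4$ | $1$ | $(8,10)$ | $x_0=0$ |
| type $(2^*)$, $n=5$ | $2$ | $(8,14)$ | none |

The points can be fixed using $\operatorname{Aut}\mathbb F_d$. In the last four rows, every equation is divisible by $x_0$.

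The four exceptions are quintics, double planes branched in degree 8 or 10, and the triple planes $w^3+a_4w+a_6=0$, which have $p_g=K^2=3$.

**Lemma 1.** *Let $\Gamma$ be a smooth projective curve of genus at least 2 in characteristic zero. Let*
$$0\to T^*\otimes\mathcal O\to\mathcal F\to K_\Gamma\to0$$
*be an extension whose class $T\to H^1(T_\Gamma)$ is injective. Then $\mathcal F$ is ample.*

*Proof.* By [Ha], it suffices that every nonzero quotient bundle $Q$ have positive degree. The image $Q'$ of $T^*\otimes\mathcal O$ in $Q$ is globally generated, and $Q/Q'$ is $K_\Gamma$ or torsion. So $\deg Q\ge0$, with equality only if $Q=Q'$ is trivial. In that case some map $\mathcal F\to\mathcal O$ is nonzero on $T^*\otimes\mathcal O$, contradicting injectivity. ∎

## 3. A uniform height inequality for discs

Let $\mathcal P_k$ be the space of forms of bidegree $(k,6)$ in $t=(t_0,t_1)$ and $x=(x_0,x_1)$. Fix any linear space $V$ with
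$$t_0^{10}\mathcal P_{2m-10}\subset V\subset\mathcal P_{2m}.$$
For $F\in V$, let $Y_F$ be the double cover $y^2=F$ of $\mathbb P^1\times\mathbb P^1$. We write $\infty$ for the point $t_0=0$.

A holomorphic map from a disc or from $\mathbb C$ to $Y_F$ has a holomorphic lift $u=(t,x,y)$, with $t$ and $x$ nowhere zero. Call the map *horizontal* if $[t]$ is nonconstant.

**Theorem C.** *There are absolute constants $m_0$ and $c_1>0$ such that, for $m\ge m_0$, the following holds on a dense Zariski open cone $V^\circ\subset V$. The set*
$$E=\{F\in V^\circ:\ Y_F\text{ has a horizontal entire curve}\}$$
*is closed in $V^\circ$ and has Hausdorff codimension at least $c_1m$. For $F\in V^\circ\setminus E$, the spherical derivative $[t]^\#(0)$ is bounded over all holomorphic maps from the unit disc to $Y_F$.*

### Conventions

In Sections 3–5, $m$ is large, and $C$ denotes absolute constants, independent of $m$, $V$ and $F$. Constants in $O_m(\cdot)$ may depend on $m$. Constants in $O_F(\cdot)$, and positive constants $c_F$, may depend on $F$ and on a chosen sequence of discs, but not on the index in the sequence.

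Fix a Hermitian norm on $\mathcal P_{2m}$ that dominates the supremum on $|t|=|x|=1$. By scaling, assume $\|F\|\le1$.

Write $D_r=D(0,r)$, and let $\langle\cdot\rangle_r$ be the mean over $|z|=r$. For a nowhere zero holomorphic pair $g$, Jensen's formula gives
$$T_g(z,r):=\frac1\pi\int_0^r\frac{ds}s\int_{D(z,s)}([g]^\#)^2=\langle\log|g(z+\cdot)|\rangle_r-\log|g(z)|.$$
Put $T_g(r)=T_g(0,r)$ and $W=t_0t_1'-t_1t_0'$. Then $[t]^\#=|W|/|t|^2$.

A lift is *balanced on $D_r$* if $|t|=|x|=1$ on $\partial D_r$. Such a lift exists for any map defined near $\overline{D_r}$, by solving the Dirichlet problem. It satisfies $|t|,|x|,|y|\le1$ on $D_r$, and
$$|t(0)|=e^{-T_t(r)},\qquad |x(0)|=e^{-T_x(r)}.$$

### A universal identity

Let $a,a'$ range over binary sextics. Let $\mathcal J$ be the variety of tuples $(a,a',x,y,x',y')$ with $x\ne0$ and
$$y^2=a(x),\qquad 2yy'=a'(x)+da_x(x').$$

**Lemma 2.** *There are regular functions $\gamma_0,\gamma_1$ on $\mathcal J$, an integer $e\ge0$, and a nonzero homogeneous polynomial $R(a,a')$ divisible by $\operatorname{disc}(a)$, such that*
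$$R=x_0\gamma_0+x_1\gamma_1,\qquad R(a,\mu a'+\kappa a)=\mu^eR(a,a').$$

*Proof.* Work over the field $\mathbb C(a,a')$, and let $\Gamma$ be the genus 2 curve $y^2=a(x)$. The tangent vectors to the universal curve that lift $a'$ form a $T_\Gamma$-torsor $J\to\Gamma$. Its class is the Kodaira–Spencer class. This is nonzero, because $a'$ is generic and the family of all genus 2 curves is not isotrivial.

By Lemma 1, $J$ is the complement of an ample divisor in a ruled surface, so it is affine. The generic fibre of $\mathcal J$ is a bundle over $J$ with fibre $\mathbb G_m\times\mathbb A^1$, so it is affine too. Hence $x_0,x_1$ generate the unit ideal on it. Clearing denominators shows that
$$I=\mathbb C[a,a']\cap(x_0,x_1)\mathcal O(\mathcal J)\ne0.$$

The ideal $I$ is stable under the connected solvable group of transformations
$$(a,a',x,y,x',y')\mapsto\big(\lambda^2a,\ \lambda^2(\mu a'+2\kappa a),\ x,\ \lambda y,\ \mu x',\ \lambda(\mu y'+\kappa y)\big).$$
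By the Lie–Kolchin theorem, $I$ contains an eigenvector. Multiply it by $\operatorname{disc}(a)$. ∎

Fix $R$ and $\gamma=(\gamma_0,\gamma_1)$ once and for all. For some $N_0\ge1$, all the $x_j^{N_0}\gamma_i$ are polynomials.

Given a lift $u$, take $a(z)=F(t(z),\cdot)$ and let primes denote derivatives. Then $\gamma$ becomes holomorphic in $z$. Using the invariance of $R$ in the charts $t_0\ne0$ and $t_1\ne0$, we get $R(a,a')=W^eR_F(t)$, where $R_F$ is a binary form of degree $2m\deg R-2e$.

For a lift balanced on $D_r$, with $1\le r\le3$, Cauchy's estimates give
$$|W|^e|R_F(t)|\le|x||\gamma|,\qquad \log|\gamma|\le-N_0\log|x|+C\log\frac3{r-|z|}+O_m(1).\tag{1}$$

**Lemma 3.** *Put $\nu=11\deg R$. For $F$ in a dense Zariski open cone $V^\circ$:*

1. *$R_F\neq0$, and its zeros have multiplicity at most $\nu$;*
2. *over $t_0\ne0$, the curve $F=0$ is smooth and each $F(t,\cdot)$ has at least four simple roots;*
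3. *the horizontal part of $F=0$ is irreducible, of geometric genus at least 2;*
4. *$|dF|\ge c_F|t_0|^\nu$ on $|t|=|x|=1$.*

*Proof.* At each point other than $\infty$, the space $V$ realizes all 2-jets of $a$.

Let $R_0$ be an irreducible factor of $R$. It does not divide its total derivative, as one sees from the coefficients of the highest derivatives. So $R_0$ and its derivative vanish together only in codimension two. For general $F$, the polynomial $R_0(a,a')$ therefore has simple zeros away from $\infty$.

In the coordinate $s$ at $\infty$, the space $V$ contains $a=s^{10}(b+sb')$ for all sextics $b,b'$. For general $b,b'$, this gives a nonzero polynomial $R(a,a')$ in $s$ of degree at most $\nu$. Semicontinuity now proves assertion 1.

Sextics with fewer than four simple roots have codimension two. With Bertini's theorem, this gives assertion 2 and the irreducibility in assertion 3. The discriminant has degree $20m$ and zeros of multiplicity at most $\nu$, so Riemann–Hurwitz gives the genus bound.

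Assertion 4 follows from smoothness away from $\infty$. Near $\infty$, it follows because the discriminant is the resultant of $F_{x_0}$ and $F_{x_1}$. ∎

**Lemma 4.** *For a map to $Y_F$ defined near $\overline{D_3}$, put $\delta=[t]^\#(0)^e\,\big|R_F\big(t(0)/|t(0)|\big)\big|$. Then*
$$T_x(2)\le Cm\,T_t(3)+C\log^+(1/\delta)+O_m(1).$$

*Proof.* Let $2\le r<r'\le3$, and use a lift balanced on $D_{r'}$. Apply the mean value inequality to $\log|\gamma|$ on $D_r$. By (1),
$$T_x(r')\le B+N_0\big(T_x(r')-T_x(r)\big)+C\log\frac1{r'-r},$$
where $B=2m(\deg R)\,T_t(3)+\log^+(1/\delta)+O_m(1)$.

Suppose $T_x(2)$ exceeds both $4B$ and a large absolute constant. Then the step $r'=r+1/T_x(r)$ multiplies $T_x$ by at least $1+1/(2N_0)$. Starting from $r=2$, the total length of these steps is less than 1. So $T_x$ is unbounded on $[2,3]$, which is absurd. ∎

**Lemma 5.** *Let $F_j\to F\in V^\circ$, and let $f_j:D_{r_j}\to Y_{F_j}$ with $r_j\to\infty$. Suppose $[t]\circ f_j$ converges locally uniformly to a nonconstant function $\tau$. Then a subsequence of the $f_j$ converges, locally uniformly off a discrete set, to an entire curve in $Y_F$ lying over $\tau$.*

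*Proof.* Translate so that $\tau'(0)\ne0$ and $R_F(\tau(0))\ne0$. By Lemma 4, $T_t(r)$ and $T_x(r)$ are bounded along the sequence for each fixed $r$.

By Montel's theorem, the lifts balanced on $D_r$ subconverge to a solution of $y^2=F(t,x)$ with $t(0),x(0)\neq0$. Divide out the zeros of the vectors $t$ and $x$, and take a diagonal subsequence. ∎

We use Zalcman's lemma [Za] in the following form. A non-normal sequence of meromorphic functions has a subsequence of rescalings $g_j(z_j+\sigma_jz)$, with $\sigma_j\to0$, that converges to a nonconstant function on $\mathbb C$ with bounded spherical derivative.

Suppose $F_j\to F\in V^\circ$, and there are unit discs in $Y_{F_j}$ with $[t]^\#(0)\to\infty$. By Zalcman's lemma and Lemma 5, $Y_F$ has a horizontal entire curve with $[t]^\#$ bounded.

This proves that $E$ is closed, and proves the last assertion of Theorem C. It also shows that every $F\in E$ has a horizontal entire curve with $[t]^\#$ bounded. It remains to bound the dimension of $E$.

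## 4. Discs with uniform estimates

Put
$$\Phi_F=y^2-F,\qquad P=d\Phi_F(u)\in(\mathbb C^5)^*,\qquad \epsilon=1/100.$$
The letter $H$ denotes a large integer, and $L=mH$. We always let $H\to\infty$ with $m$ fixed.

**Proposition 6.** *There are absolute constants $\rho\in(0.9,1)$ and $A,\lambda\in\mathbb N$ with the following property. For each $F\in E$, and for infinitely many $H$, there are holomorphic maps $u:D_1\to\mathbb C^5$ and $q:D_\rho\to\mathbb C^5$ such that:*

- **(a)** *$\Phi_F(u)=0$ and $|t|,|x|,|y|\le1$;*
- **(b)** *$P\cdot q=h$, where $h=(t_0W)^\lambda$, and $|q|\le e^{AL}$;*
- **(c)** *$\langle\log|P|\rangle_{\rho^3}\ge-\epsilon L$;*
- **(d)** *for some integers $i\in[H,AH]$ and $j\in[0,AL]$, we have $|t|\le e^{-i}$ and $|x|\le e^{-j}$ on $D_s$, where $s=e^{-AH}$, and*
$$|F(t(0),x(0))|\ge e^{-2mi-6j-H},\qquad|W(0)|\ge e^{-AH}.$$

*Proof.* **Step 1: choice of discs.** Let $f$ be a horizontal entire curve such that $\tau=[t]\circ f$ has bounded spherical derivative. Put $\Theta(r)=\sup_zT_\tau(z,r)$. This is finite and tends to infinity. Covering a disc of radius $2r$ by discs of radius $r/2$ gives $\Theta(2r)\le C\Theta(r)$.

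Choose $z_r$ with $T_\tau(z_r,r)\ge\Theta(r)/2$, and $r'<r$ with $T_\tau(z_r,r')=\Theta(r)/4$. Then $r'\sup_{D(z_r,r')}\tau^\#\to\infty$.

Apply Zalcman's lemma and Lemma 5 along a sequence $r\to\infty$. They give $w_r\in D(z_r,3r'/2)$ and $\sigma_r=o(r')$ such that $f(w_r+\sigma_rz)$ converges, off a discrete set, to a horizontal entire curve. By Lemma 3(3), the limit does not lie over $F=0$.

Replace $w_r$ by $w_r+\sigma_r\zeta$ for a general fixed $\zeta$. Then the convergence is uniform near $0$, and for the limit curve none of $W$, $t_0$, $R_F(t)$, $F(t,x)$ vanishes at $0$.

Since $|w_r-z_r|\le2r'$, we have $D(w_r,3\varrho)\supset D(z_r,\varrho)$ for $\varrho\ge r'$. Hence $T_\tau(w_r,3r)\ge\Theta(r)/4$.

Put $H=\lfloor\Theta(r)/5\rfloor$ and $\sigma=\sigma_r/(3r)$. Let $u$ be a lift of $f(w_r+3rz)$ balanced on $D_1$. For large $H$,
$$T_t(1)\ge\tfrac54H,\qquad T_t(3)\le CH,\qquad T_x(2)\le CL,\qquad |t|\ge e^{-CH}\text{ on }D_1.\tag{2}$$
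The third bound is Lemma 4. For the fourth, the Green function of $D_1$ is at most $\log(2/|z-w|)$, so $-\log|t(z)|\le T_t(z,2)\le\Theta(6r)$.

**Step 2: proof of (c) and (d).** We have $c_F/\sigma\le[t]^\#(0)=|W(0)|/|t(0)|^2$ and $|W(0)|\le1$. Since $\sigma\to0$, it follows that $\sigma\ge e^{-CH}$ and $|W(0)|\ge e^{-CH}$.

On a disc $D_{c_F\sigma}$, both $[t]^\#$ and $[x]^\#$ are $O_F(1/\sigma)$. There $\log|t|$ and $\log|x|$ are harmonic up to $O_F(1)$. They are nonpositive, and at least $-CL$ at $0$. By Harnack's inequality they vary by $O_F(1)$ on $D_{c_F\sigma/L}$. This disc contains $D_s$ when $A$ is large enough. Together with (2) and the choice of centre, this proves (d).

Lemma 3(4) and homogeneity give
$$|P|\ge c_F|t|^{2m}|x|^6|t_0|^\nu.\tag{3}$$
The functions $T$ are convex in $\log r$. So (2) gives
$$\langle2m\log|t|+6\log|x|\rangle_{\rho^3}\ge-CL\log(1/\rho).$$
Also $\langle\log|t_0|\rangle_{\rho^3}\ge\log|t_0(0)|\ge-CH$. Fix an absolute $\rho$ close enough to 1. Then (c) holds for large $m$. From now on, constants may depend on $\rho$.

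**Step 3: a pointwise lower bound for $x$.** We claim that
$$|x|\ge e^{-CL}|t_0W|^C\quad\text{on }D_{\rho^{1/2}}.\tag{4}$$
By (1), (2) and the Poisson inequality, $|\gamma|\le e^{CL}$ on $D_{\rho^{1/4}}$. Let $Z\subset\mathbb P^1$ be the zero set of $t_0R_F$. By (1) and Lemma 3(1),
$$|x|\ge e^{-CL}|W|^e\operatorname{dist}([t],Z)^\nu\quad\text{on }D_{\rho^{1/4}},\tag{5}$$
where the distance is chordal.

So it remains to treat a point $z_0\in D_{\rho^{1/2}}$ with $W(z_0)\ne0$ and with $[t(z_0)]$ in a small fixed neighbourhood of some $\zeta\in Z\setminus\{\infty\}$.

Put $\kappa=\min(1,|W(z_0)|)$ and $s_0=\kappa e^{-L}$. On $D(z_0,s_0)$ we have $|W|\ge\kappa/2$. On this disc $[t]$ varies by $o(1)$, since $[t]^\#\le e^{CH}$.

Let $\ell$ be a unit linear form vanishing at $\zeta$. We have $|W|\le C(|\ell(t)|+|\ell(t)'|)$. By Cauchy's estimate, the maximum of $|\ell(t)|$ on $\partial D(z_0,s_0)$ is at least $\kappa s_0/C$.

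Put $M(\varrho)=\max_{|z-z_0|=\varrho}\log|x|$. By (5), $M(s_0)\ge C\log s_0$. The function $M$ is convex in $\log\varrho$ and is nonpositive up to an absolute radius. Therefore
$$M(s_0)-M(s_0/10)\le C.$$
So $\hat x(z)=e^{-M(s_0)}x(z_0+s_0z)$ is bounded by 1 on $D_1$, and its supremum on $D_{1/10}$ is at least $1/C$. To prove (4), it suffices to show $|\hat x(0)|\ge c_F$ for large $H$, uniformly in $z_0$.

Suppose not. Along a sequence, $\hat x$ then converges to a nonzero holomorphic pair vanishing at $0$. The maps $[\hat x]$ have bounded area near $0$, by Jensen's formula. They are not normal at $0$, by Hurwitz's theorem.

Zalcman's lemma gives a nonconstant meromorphic function $\chi$ of finite area, hence a rational function. After passing to a subsequence, $[t]$ tends to a constant $\zeta'\ne\infty$. All our maps lift to $Y_F$, so the pullback by $\chi$ of the divisor of $F(\zeta',\cdot)$ has even multiplicities.

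By Lemma 3(2), $\chi$ is ramified at every preimage of four distinct points. Riemann–Hurwitz gives $2\deg\chi-2\ge2\deg\chi$, a contradiction. This proves (4).

**Step 4: proof of (b).** By (2), (3) and (4), some absolute power $g$ of $t_0W$ satisfies $|g|\le e^{CL}|P|$ on $D_{\rho^{1/2}}$. We use the usual Koszul construction from the corona problem.

Put $\phi_k=\overline{P_k}/|P|^2$. The functions $g^3\phi_k$ and $g^3\phi_k\bar\partial\phi_l$ extend smoothly across the zeros of $P$, and are bounded by $e^{CL}$. The Cauchy transform gives solutions of $\bar\partial w_{kl}=g^3\phi_k\bar\partial\phi_l$ with $|w_{kl}|\le e^{CL}$. Set
$$q_k=g^3\phi_k+\sum_lP_l(w_{kl}-w_{lk}).$$
Since $\sum P_l\phi_l=1$, the tuple $q$ is holomorphic and $P\cdot q=g^3$. ∎

## 5. The volume estimate

Fix $H,i,j$. Let $E_{H,i,j}$ be the set of $F\in V$ with $\|F\|\le1$ that admit data (a)–(d). Put $\eta=e^{-10AL}$.

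There is an absolute integer $K$ with the following property. Truncating the Taylor series of $u$ and $q$ to degree less than $N=KL$ changes $u$, $u'$ and $q$ by at most $\eta^2$ on $\overline{D_{\rho^2}}$.

Now let $F\in V$ be arbitrary, and let $u,q$ be arbitrary 5-tuples of polynomials of degree less than $N$. Define $P,W,h$ by the same formulas as before, and put
$$\Psi(F,u,q)=\Big(F,\ u,\ e^{-AL}q,\ e^it(s\,\cdot),\ e^jx(s\,\cdot),\ \eta^{-1}\Phi_F(u),\ \eta^{-1}(P\cdot q-h)\Big).$$
Give each polynomial block the normalized $L^2$ norm on $|z|=\rho^2$.

The image $\mathcal G$ of $\Psi$ is the graph of a polynomial map of degree at most $3m$. It is a closed complex submanifold of a Hermitian vector space, of dimension $n_1=\dim V+10N$. By Bézout's theorem, its degree is at most $(3m)^{n_1}$.

Let $\mathbb B$ be the ball of radius 5 about the origin. Define $\psi=\psi_1+\psi_2+\psi_3$, where
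$$\psi_1=\langle\log(|P|+\eta)\rangle_{\rho^3},\qquad\psi_2=\log\big|e^{2mi+6j}F(t(0),x(0))\big|,\qquad\psi_3=\frac{\epsilon m}A\log|W(0)|.$$
Each $\psi_l$ is plurisubharmonic on $\mathcal G$, and is bounded above by $O_m(1)$ on $\mathcal G\cap\mathbb B$.

Let $\mathcal N\subset V$ be the open $\eta^2$-neighbourhood of $E_{H,i,j}$. Truncating the data (a)–(d) shows that, for large $H$,
$$\text{above each }F\in\mathcal N\text{ there is a point of }\mathcal G\text{ of norm}\le4\text{ with }\psi\ge-3\epsilon L.\tag{6}$$
Indeed, truncation does not increase $L^2$ norms on circles. Truncation and the change of $F$ create residuals of size $O_m(\eta^2e^{AL})\le\eta$, and change $P$ by less than $\eta$. So $\psi_1,\psi_3\ge-\epsilon L$ and $\psi_2\ge-H-1$.

We will show that the projection $\mathcal G\to V$ has a very small Jacobian at points like these.

**Lemma 7.** *Let $V'\subset\mathcal P_{2m}$ have codimension $k$, where $1\le k\le2m$. There are a binary form $p$ of degree $k$ and norm 1, and linear maps $B_\tau:\mathcal P_{2m}\to V'$ homogeneous of degree $k$ in $\tau\in\mathbb C^2$, such that*
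$$(B_t\xi)(t,x)=p(t)\xi(t,x)\qquad\text{for all }\xi\in\mathcal P_{2m}.$$
*The coefficients of $B_\tau$ are $O_m(1)$.*

*Proof.* Consider the map $\mathcal P_{2m-1}\to\mathcal P_{2m}/V'$ given by $G\mapsto(\tau_0t_1-\tau_1t_0)G$.

Suppose it is never surjective. Then each point $[\tau]$ gives a nonzero functional on $\mathcal P_{2m}/V'$ that factors through restriction to $t=\tau$. For $k+1\le2m+1$ distinct points these functionals are linearly independent, which is impossible.

So some $k\times k$ minor $p(\tau)$ is nonzero. By Cramer's rule, there is $G_\tau(\xi)$, linear in $\xi$ and of degree $k-1$ in $\tau$, with
$$B_\tau\xi:=p(\tau)\xi-(\tau_0t_1-\tau_1t_0)G_\tau(\xi)\in V'.$$
Use orthonormal bases and take the minor of largest norm. By compactness of the Grassmannian, this norm is bounded below in terms of $m$. Divide by it. ∎

Put $k=\lfloor\epsilon m/(20A)\rfloor$.

**Lemma 8.** *Let $H$ be large. At every point of $\mathcal G\cap\mathbb B$ with $\psi>-3\epsilon L-1$, the differential of $\mathcal G\to V$ has more than $k-70$ singular values smaller than $e^{-\epsilon L}$.*

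*Proof.* All pointwise estimates below are on $\overline{D_{\rho^3}}$. There $u$ and its first two derivatives are bounded, and $|q|\le Ce^{AL}$. The functions $\Phi_F(u)$, $\Phi_F(u)'$ and $P\cdot q-h$ are at most $C\eta$ in modulus. The hypothesis gives $\psi_l\ge-4\epsilon L$ for each $l$.

Suppose the conclusion fails. The space $V$ has codimension at most 70 in $\mathcal P_{2m}$. So some $V'\subset V$, of codimension $k$ in $\mathcal P_{2m}$, has a linear lift to the tangent space of $\mathcal G$ of norm at most $e^{\epsilon L}$.

Take the $u$-component of this lift and compose it with $B_{t(z)}$ from Lemma 7. For every $\xi\in\mathcal P_{2m}$ we obtain a polynomial vector $v_\xi(z)\in\mathbb C^5$ with
$$|v_\xi|=O_m(e^{\epsilon L}\|\xi\|),\qquad P\cdot v_\xi=p(t)\xi(t,x)+O_m(\eta e^{\epsilon L}\|\xi\|).\tag{7}$$

**A point near the centre.** From $\psi_3\ge-4\epsilon L$ we get $|W(0)|\ge e^{-4AH}$. Put $w=e^{-5AH}$.

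For each of the $k+1$ unit linear factors $\ell$ of $t_0p$, write $\ell(t(z))=\alpha+\beta z+O(|z|^2)$. Then $|\alpha|+|\beta|\ge e^{-4AH}/C$. Choose a radius in $[w/2,w]$ at distance at least $w/(8k+8)$ from all the numbers $|\alpha/\beta|$. On the circle of this radius, $|W|$ and all the $|\ell(t)|$ are at least $e^{-10AH}$. By the choice of $k$, on this circle
$$|h\,W\,p(t)|\,|t|\ge e^{-\epsilon L}.\tag{8}$$

By the maximum principle, the circle contains a point $z_0$ at which
$$|F(t,x)|\ge e^{-2mi-6j-4\epsilon L}\ge e^{-9AL}.\tag{9}$$
The fourth and fifth blocks of $\Psi$ give $|t(z_0)|\le Ce^{-i}$ and $|x(z_0)|\le Ce^{-j}$.

**An almost tangent vector field.** Choose unitary coordinates $\tilde t,\tilde x$ with $\tilde t_1(z_0)=\tilde x_1(z_0)=0$. Let $F_0$ and $F_1$ be the values of $F$ and $\partial F/\partial\tilde x_1$ at $\tilde t=\tilde x=(1,0)$. By (9),
$$\log|F_0|\ge-4\epsilon L-O_m(1).\tag{10}$$

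Put
$$\theta=F_0\tilde x_0\,\partial_{\tilde x_1}+\tfrac12F_1y\,\partial_y,\qquad \xi_0=F_1F-F_0\tilde x_0\,\partial_{\tilde x_1}F.$$
Then $\theta\Phi_F=F_1\Phi_F+\xi_0$. The form $\xi_0$ vanishes at $\tilde t=\tilde x=(1,0)$. So $\xi_0=\tilde t_1G_1+\tilde x_1G_2$, where $G_1,G_2$ have coefficients $O_m(1)$. Define
$$v=p(t)\,\tilde t_0\tilde x_0\,\theta-\tilde t_1\tilde x_0\,v_{\tilde t_0G_1}-\tilde t_0\tilde x_1\,v_{\tilde x_0G_2}.$$
By (7), $|v|=O_m(e^{\epsilon L})$ and $P\cdot v=O_m(\eta e^{\epsilon L})$. At $z_0$, only the first term of $v$ survives.

**A determinant.** Let $e_1=(t,0,my)$ and $e_2=(0,x,3y)$ be the Euler vectors. They satisfy $P\cdot e_1=2m\Phi_F$ and $P\cdot e_2=6\Phi_F$. Consider the polynomial
$$S=\det(e_1,e_2,u',v,q).$$
Let $\Lambda$ be the row of cofactors of the last column. The covector $P$ almost annihilates the first four columns, and almost sends the last to $h$. Cramer's rule therefore gives
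$$|SP-h\Lambda|\le e^{-8AL}.\tag{11}$$

We have $|h\Lambda|=O_m(e^{\epsilon L})$ and $\eta|S|\le1$. Hence $|S|(|P|+\eta)=O_m(e^{\epsilon L})$. Since $|P|=O_m(1)$ and $\psi_1\ge-4\epsilon L$, the function $\log|S|$ has a nonnegative majorant on $|z|=\rho^3$ with mean at most $5\epsilon L+O_m(1)$. The Poisson kernel at $z_0$ is at most 2, so
$$\log|S(z_0)|\le11\epsilon L.\tag{12}$$

On the other hand, at $z_0$ the last cofactor is a block triangular determinant:
$$|\Lambda_5|=|W\,p(t)|\,|t|\,|x|^3|F_0|.$$
At this point $|F(t,x)|=|t|^{2m}|x|^6|F_0|$ and $|t|\le Ce^{-H}$. By (8) and (10),
$$|h\Lambda_5|\ge e^{-\epsilon L}|t|^{-m}|F_0|^{1/2}|F(t,x)|^{1/2}\ge e^{(1-4\epsilon)L}|F(t,x)|^{1/2}.$$
By (9), the error in (11) is negligible in comparison, and $|P_5|=2|y|\le3|F(t,x)|^{1/2}$. Thus $\log|S(z_0)|\ge(1-5\epsilon)L$. This contradicts (12). ∎

### Proof of Theorem C

We use two standard facts about $n$-dimensional complex submanifolds of a Hermitian vector space.

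- If the submanifold is algebraic of degree $\delta$, its volume in a ball of radius $r$ is at most $\delta\pi^nr^{2n}/n!$.
- If it is closed and $\varphi\ge0$ is plurisubharmonic on it, the integral of $\varphi$ over its intersection with the unit ball about one of its points $o$ is at least $\varphi(o)\pi^n/n!$. This is the mean value inequality on minimal submanifolds [MS].

Take $\varphi=\max(0,e^\psi-e^{-3\epsilon L-1})$. The fibres $\mathcal G_F$ of $\mathcal G\to V$ have dimension $10N$. By (6), for $F\in\mathcal N$,
$$\int_{\mathcal G_F\cap\mathbb B}\varphi\ge e^{-L}\frac{\pi^{10N}}{(10N)!}.$$

All singular values of the projection are at most 1. By Lemma 8, its real Jacobian is at most $e^{-2\epsilon(k-70)L}$ wherever $\varphi>0$ in $\mathbb B$. The coarea formula gives
$$\operatorname{vol}(\mathcal N)\,e^{-L}\frac{\pi^{10N}}{(10N)!}\le O_m(1)\,e^{-2\epsilon(k-70)L}\,(75m)^{n_1}\frac{\pi^{n_1}}{n_1!}.$$
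Here $n_1=10KL+O(m)$, while $k$ is proportional to $m$. For large $m$ we get
$$\operatorname{vol}(\mathcal N)\le e^{-c_2mL},$$
with $c_2>0$ absolute.

Take a maximal $2\eta^2$-separated subset of $E_{H,i,j}$. It gives a cover of $E_{H,i,j}$ by
$$O_m\big(e^{-c_2mL}(\eta^2)^{-2\dim V}\big)$$
balls of radius $2\eta^2=2e^{-20AL}$.

For each $H$ there are $O(L^2)$ pairs $(i,j)$. By Proposition 6, each point of $E$ in the unit ball belongs to some $E_{H,i,j}$ for infinitely many $H$. Put $c_1=c_2/(40A)$. The sum of the $(2\dim V-c_1m)$-th powers of the radii of all these balls, over all large $H$, converges. Hence $E$ has Hausdorff dimension at most $2\dim V-c_1m$. ∎

## 6. Proof of Theorem A

Consider the first two rows of the table, and put $2m=b$. In affine coordinates on $\mathbb F_d\setminus\{t_0=0\}=\mathbb C\times\mathbb P^1$, the equations are polynomials $\sum_{i\le6}a_i(t)x^i$ with $\deg a_i\le2m-id$. For the second kind, they must also vanish to order 4 at two points over $\infty$.

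Since $d\le1$, every polynomial with all $\deg a_i\le2m-10$ satisfies these conditions. So the space $V$ of equations is of the form used in Theorem C, and $2m\ge p_g$.

Let $F\in V^\circ\setminus E$, and let $X$ be the corresponding Horikawa surface. It is birational to $Y_F$ over $\mathbb P^1$, so horizontal discs in $X$ give discs in $Y_F$. Thus $(\pi\circ f)^\#(0)$ is bounded over all $f:D_1\to X$.

It follows that entire curves lie in fibres. These fibres must be singular, since the smooth fibres have genus 2. It also follows that the Kobayashi pseudodistance separates points in different fibres.

Let $o$ lie in a smooth fibre. Suppose there are discs $f_j$ with $f_j(0)\to o$ and $|f_j'(0)|\to\infty$. Apply Brody's lemma on the discs of radius $|f_j'(0)|^{-1/2}$. Since the maps $\pi\circ f_j$ are equicontinuous, we get a nonconstant entire curve in the fibre through $o$, which is impossible. So the Kobayashi–Royden metric is bounded below near $o$, and $o$ is separated from every other point.

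Finally, shrink $V^\circ$ so that the classifying map is a submersion onto a smooth Zariski open set $U\subset\mathcal M$. The image of $V^\circ\setminus E$ is open. Its complement $\mathcal E$ has preimage contained in $E$. A submersion is locally a product, so $\mathcal E$ has Hausdorff codimension at least $c_1m$. ∎

## 7. Proof of Theorem B

In this section $C$ is a curve of geometric genus $g$. Quintics and double planes branched in degree 10 are covered by [CR] and [RR]. In the other cases we may replace the minimal model by the smooth cover $X$ from Section 2.

A surface of general type has only finitely many curves of bounded degree and genus at most 1. We may therefore discard any set of curves of bounded degree.

We use the following consequence of Vojta's height inequality [Voj]. Suppose a smooth projective surface is fibred with general fibre $\Gamma$ of genus at least 2, and $\mathcal A$ is ample. Then there is a constant $c$ such that every horizontal curve satisfies
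$$\mathcal A\cdot C\le c\big(\max(0,2g-2)+\Gamma\cdot C\big).\tag{13}$$

### The variational argument

In each case $X=\{\Phi=0\}$ lies in the total space $\mathbb L$ of a line bundle on $\Sigma$ or $\mathbb P^2$. The equation varies in an affine space with vector space $V$. For double covers, $V$ consists of the branch equations. For triple planes, $V=\{\xi_4w+\xi_6\}$.

Let $f:C\to X$ be the normalization of a curve. Let $N$ be its normal sheaf modulo torsion. Then
$$\deg N\le2g-2-K_X\cdot C.$$

The pairs $(\Phi,f)$ are parametrized by countably many smooth varieties. For very general $\Phi$, generic smoothness shows that every $f$ deforms to first order in every direction of $V$. So there are sections $v_\xi$ of $f^*T_{\mathbb L}/T_C$, linear in $\xi\in V$, with $d\Phi(v_\xi)=\xi|_C$.

For a globally generated line bundle $\mathcal L$ on the base surface, put $M_{\mathcal L}=\ker(H^0(\mathcal L)\otimes\mathcal O\to\mathcal L)$. If $G\cdot H^0(\mathcal L)\subset V$, then $\ell\mapsto v_{\ell G}$ induces a map $f^*M_{\mathcal L}\to N$.

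Let $o$ be a general point of $C$. Suppose that $\theta$ is a vector field on $\mathbb L$, not tangent to $C$ at $o$, such that
$$d\Phi(\theta)|_X=\xi_0=\sum\ell_iG_i,\qquad \ell_i\in H^0(\mathcal L_i),\quad \ell_i(o)=0,\quad G_i\,H^0(\mathcal L_i)\subset V.\tag{14}$$
Evaluate the identity $\theta=(\theta-v_{\xi_0})+\sum v_{\ell_iG_i}$ at $o$. It shows that
$$H^0(N)\ne0,\quad\text{or some map }f^*M_{\mathcal L_i}\to N\text{ is nonzero}.\tag{15}$$
The kernel of such a map is a subsheaf of a trivial bundle, so its image has degree at least $-\mathcal L_i\cdot C$. In either case, for some $i$,
$$2g-2\ge(K_X-\mathcal L_i)\cdot C.\tag{16}$$

For a double cover, any vector field $\theta_0$ on the rational base surface lifts linearly to $\mathbb L$, and the lift satisfies $d\Phi(\theta)|_X\in V$. If $y(o)\ne0$, adding a multiple of $y\partial_y$ makes this section $\xi_0$ vanish at $o$.

### The families in the table

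Discard the curves in fibres of a ruling, the curves over $\Delta$, and the ramification curves.

Take $\theta_0=t_0^dx_0\partial_{x_1}$ if $d\ge1$. If $d=0$, take a nonzero vector field on the $x$-line vanishing at the blown-up points. In either case $\theta_0$ lifts to $\Sigma$. Discard the curves on which it vanishes. It is then transverse to the image of $C$ at $o$.

Choose sections $\ell_1$ of $\mathcal O(\Gamma)$ and $\ell_2=x_1-\mu t_0^dx_0$ of $\mathcal O(\Delta_\infty)$ that vanish at $o$. From the table, the monomials
$$t_0^{\,b-(i+1)d}x_0^{\,a-1-i}x_1^{\,i}$$
have nonnegative exponents and vanish to order at least 4 at the blown-up points. Here $0\le i\le a-1$ in the first two rows, and $0\le i\le a-2$ in the other rows, where $x_0$ divides $\xi_0$.

Hence the restriction of $\xi_0/\ell_2$ to the fibre through $o$ extends to some $G_2\in H^0(D-\Delta_\infty)$. Then $\xi_0-\ell_2G_2=\ell_1G_1$. So (16) holds with $\mathcal L_i=\Gamma$ or $\Delta_\infty$.

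The class $K_X$ is the pullback of the following class on $\Sigma$:

- $\Delta_\infty+\frac{n-1-d}2\Gamma$ when $a=6$, plus the strict transform of $\{t_0=0\}$ for the second kind;
- $2\Delta+2\Gamma-E_1$ for type $(1^*)$;
- $2\Delta+3\Gamma$ for type $(2^*)$.

So $K_X-\mathcal L_i-\Gamma$ is effective, except when $n=3$ and $\mathcal L_i=\Gamma$. In that case $d=0$, the class $K_X-\Gamma-\Delta$ is effective, and $|\Delta|$ defines a second fibration, of genus 2 or 3.

After discarding finitely many curves, $2g-2$ therefore bounds the degree of $C$ over the base of one of these fibrations. Now (13) proves the theorem for these families.

### Octic double planes and triple planes

Here $K_X$ is the pullback of $\mathcal O_{\mathbb P^2}(1)$. We first check (14) with all $\mathcal L_i=\mathcal O(1)$.

For double planes, take any $\theta_0$ transverse to the image of $C$ at $o$.

For triple planes, discard the curves over members of the pencil $\langle a_4^3,a_6^2\rangle$. Let $\hat o\in\mathbb C^3$ represent the image of $o$. Choose $\theta\in\mathfrak{gl}_3$ with $\theta(\hat o)\ne0$ and $\theta a_4(\hat o)=\theta a_6(\hat o)=0$. By Euler's identity, $\theta(\hat o)$ is not radial. It is tangent to the pencil, so it is not tangent to $C$. This gives (14).

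Now apply (15). If $H^0(N)\ne0$, then $2g-2\ge K_X\cdot C$ and we are done.

Otherwise, the kernel of $f^*M_{\mathcal O(1)}\to N$ is a line subbundle of $\mathcal O_C^3$, of degree $-\delta$ say. It defines a map $\ell:C\to\check{\mathbb P}^2$ of degree $\delta$, and the line $\ell(z)$ passes through the image of $f(z)$. Comparing degrees gives
$$\delta\le2g-2.\tag{17}$$
If $\delta=0$, then $C$ lies over a line and can be discarded.

Let $Y\subset X\times\check{\mathbb P}^2$ be the incidence variety, a $\mathbb P^1$-bundle over $X$. The curve $C$ lifts to $Y$. The smooth fibres of $Y\to\check{\mathbb P}^2$ are hyperelliptic curves of genus 3, or curves of genus 4 on a quadric cone.

We claim that the moduli map of this family is generically finite. The pencil of degree 2 or 3 on such a curve is unique. So isomorphisms between fibres come from weighted changes of coordinates. For $(r,k)=(2,8)$ or $(3,6)$, consider an equation
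$$w^r+z_0^k+z_1^k+z_2z_0^{k/2}z_1^{k/2-1}+O(z_2^2).$$
Moving the line $z_2=0$ changes the restricted equation, to first order, by $(\alpha z_0+\beta z_1)z_0^{k/2}z_1^{k/2-1}$. This lies in the Jacobian ideal $(w^{r-1},z_0^{k-1},z_1^{k-1})$ only if $\alpha=\beta=0$. This condition is open, so the claim holds for general $X$.

The Kodaira–Spencer map is therefore injective over a dense open set $U'\subset\check{\mathbb P}^2$. By Lemma 1, $\Omega_Y$ is relatively ample over $U'$.

Let $\mathcal A_Y$ be ample on $Y$. For suitable $l,l'>0$, the bundle
$$\mathcal O_{\mathbb P(\Omega_Y)}(l)\otimes\mathcal A_Y^{-1}\otimes\mathcal O_{\check{\mathbb P}^2}(l')$$
is generated over $U'$ by its global sections. If $\ell(C)$ meets $U'$, pull back a section that does not vanish on the tangent lift of $C$. With (17), this gives
$$\mathcal A_Y\cdot C\le l(2g-2)+l'\delta\le(l+l')(2g-2).$$

Otherwise $\ell(C)$ is one of the finitely many curves in $\check{\mathbb P}^2\setminus U'$. Then $C$ lies on one of finitely many surfaces in $Y$ fibred over these curves. The components of their general fibres move on $X$, so they have genus at least 2.

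Apply (13) to the Stein factorizations of resolutions of these surfaces, discarding the finitely many curves in their singular loci. Together with (17), this gives the required bound. ∎

## References

- [ANY] A. Aravena, J. Negrete, W. Yeong, *Pseudo-hyperbolicity of Horikawa surfaces*, arXiv:2608.08276.
- [BDR] D. Brotbek, B. de Oliveira, E. Rousseau, *Surfaces of general type with extremal cotangent dimension*, arXiv:2609.18798.
- [CR] I. Coskun, E. Riedl, *Algebraic hyperbolicity of the very general quintic surface in $\mathbb P^3$*, Adv. Math. 350 (2019).
- [GHX] B. Guo, L. Hou, S.-Y. Xie, *Kobayashi Hyperbolicity Conjecture*, arXiv:2612.13488.
- [Gr] H. Grauert, *Mordells Vermutung über rationale Punkte auf algebraischen Kurven und Funktionenkörper*, Publ. Math. IHÉS 25 (1965).
- [Ha] R. Hartshorne, *Ample vector bundles on curves*, Nagoya Math. J. 43 (1971).
- [Ho] E. Horikawa, *On deformations of quintic surfaces*, Invent. Math. 31 (1975); *Algebraic surfaces of general type with small $c_1^2$*, I, Ann. of Math. 104 (1976); II, Invent. Math. 37 (1976).
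- [Li] Y. Liu, *Construction of hyperbolic Horikawa surfaces*, Ann. Inst. Fourier 68 (2018).
- [MS] J. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973).
- [RR] X. Roulleau, E. Rousseau, *On the hyperbolicity of surfaces of general type with small $c_1^2$*, J. London Math. Soc. 87 (2013).
- [Voi] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996).
- [Voj] P. Vojta, *On algebraic points on curves*, Compositio Math. 78 (1991).
- [Za] L. Zalcman, *A heuristic principle in complex function theory*, Amer. Math. Monthly 82 (1975).
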